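\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[unicode]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Periodic tilings and square-free cardinalities]{The periodic tiling conjecture for square-free cardinalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a tile of $\ZZ^d$ whose cardinality is a product of two distinct primes always admits a periodic tiling. We also construct a tile with no periodic tiling whose cardinality is a product of nine distinct primes.
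\end{abstract}

\maketitle

\section{Introduction}

In 1977, Newman~\cite{New77} showed that every tiling of the integers by translates of a finite set is periodic. Here a finite subset $F$ of an abelian group $G$ is a \emph{tile} if it has a \emph{complement}, meaning a set $T\subseteq G$ such that each element of $G$ is uniquely of the form $f+t$ with $f\in F$ and $t\in T$. The tiling is \emph{periodic} if $T$ is invariant under a subgroup of finite index. Newman's statement already fails in $\ZZ^2$, where the rows of a tiling by dominoes can be shifted independently. The following weaker statement goes back to Stein~\cite{Ste74}, Gr\"unbaum--Shephard~\cite{GS87}, and Lagarias--Wang~\cite{LW96}.

\begin{conjecture}[Periodic tiling]\label{ptc}
Every tile of $\ZZ^d$ has a periodic complement.
\end{conjecture}

Bhattacharya~\cite{Bha20} proved the conjecture for $d=2$ (see also~\cite{GT21}), and Greenfeld--Tao~\cite{GT24} disproved it for large $d$. In arbitrary dimension, the basic positive result concerns the cardinality of the tile: Szegedy~\cite{Sze98} proved the conjecture when $|F|$ is a prime or $|F|=4$. The prime case was revisited by Horak--Kim~\cite{HK16} and Kari--Szabados~\cite{KS20}, and Khetan~\cite{Khe21} treated the square of a prime in dimension $d=3$. The first cardinality that these theorems do not cover is $6$.

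In dimension one, the factorization of $|F|$ governs what is known about the structure of tiles. Coven--Meyerowitz~\cite{CM99} characterized the tiles of $\ZZ$ whose cardinality has at most two prime divisors, while three prime divisors are much harder (see {\L}aba--Londner~\cite{LL23}). On the negative side, the construction of~\cite{GT24} uses many unknown functions with values in a cyclic $2$-group, so the cardinality of the resulting tile is divisible by a large power of $2$. This leaves the question of whether Szegedy's theorem extends from primes to products of distinct primes.

We show that it does for two primes, and that it does not in general.

\begin{theorem}\label{pos}
Let $p$ and $q$ be distinct primes. Every tile of cardinality $pq$ in $\ZZ^d$, or in any finitely generated abelian group, has a periodic complement.
\end{theorem}

\begin{theorem}\label{neg}
There are a positive integer $d$ and a product $N$ of eight distinct primes such that, for every sufficiently large integer $L$, some tile of $\ZZ^d$ of cardinality $NL$ has no periodic complement. In particular, conjecture~\ref{ptc} fails for a tile whose cardinality is a product of nine distinct primes.
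\end{theorem}

\begin{remark}
We in fact characterize the tiles of cardinality $pq$, in theorem~\ref{str}. The characterization also shows that they are \emph{spectral}, that is, that $\ell^2(F)$ has an orthogonal basis of characters. For subsets of $\ZZ$ this was known from~\cite{CM99} and {\L}aba~\cite{Lab02}. For tiles of unrestricted cardinality it is false, by Kolountzakis--Matolcsi~\cite{KM06}.
\end{remark}

\begin{remark}
Our arguments do not decide the cardinalities $p^2$, or the products of between three and eight distinct primes. We do not expect the number nine to be optimal.
\end{remark}

The proof of theorem~\ref{pos} starts, as in~\cite{Bha20}, from the spectral measure of a random tiling and from the dilation lemma of Tijdeman~\cite{Tij95}. These produce two families of characters, one for each prime. An estimate on the variance of integer-valued functions forces the two families to meet after reduction modulo some prime, and a common point lifts to a periodic tiling.

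Three ingredients of the proof of theorem~\ref{neg} are due to Greenfeld--Tao~\cite{GT24}: viewing tilings as graphs of functions, merging several tiles into one by a random partition, and obtaining aperiodicity from the last non-zero digits of $2$-adic integers. What we add is an encoding in which every unknown function takes values modulo a different prime, and the information is carried by the slopes of these functions. Both proofs are self-contained.

\section{Proof of periodicity}

Let $p$ and $q$ be distinct primes, and $n=pq$. Let $G$ be a finitely generated abelian group, and $\widehat G$ its group of characters with values in the unit circle. We write $[g]$ for the element of the group ring $\ZZ[G]$ that corresponds to $g\in G$. Each $\chi\in\widehat G$ extends to a ring homomorphism $a\mapsto a(\chi)$ from $\ZZ[G]$ to $\CC$; in particular, $a(1)$ is the sum of the coefficients of $a$. By an \emph{$r$-gon} we mean a coset, in the unit circle, of the group $\mu_r$ of $r^{\text{th}}$ roots of unity.

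\begin{definition}
Let $F\subseteq G$ be finite. An \emph{$r$-gonal partition} of $F$ is a partition into blocks of size $r$ such that a single character of $G$ maps every block onto an $r$-gon.
\end{definition}

Theorem~\ref{pos} is a consequence of the following description of the tiles.

\begin{theorem}\label{str}
Let $F\subseteq G$ be a tile of cardinality $pq$. After possibly interchanging $p$ and $q$, there are a $p$-gonal partition $F=B_1\cup\dots\cup B_q$ and a character $\eta$ of finite order such that $\eta$ is constant on each block, and the $q$ values $\eta(B_1),\dots,\eta(B_q)$ form a $q$-gon.
\end{theorem}

\begin{proof}[Proof that theorem~\ref{str} implies theorem~\ref{pos}]
Let $\chi$ be a character that maps every $B_i$ onto a $p$-gon, and let $\Lambda$ be the subgroup generated by the sets $B_i-B_i$. Then $\chi(\Lambda)\subseteq\mu_p$. The group of all roots of unity is divisible, so $\chi|_\Lambda$ extends to a character $\psi$ of $G$ whose values are roots of unity. This character also maps every $B_i$ onto a $p$-gon, and it has finite order because $G$ is finitely generated.

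The arc $W_r=\{e^{2\pi i\theta}\mid 0\leqslant\theta<1/r\}$ contains exactly one point of each $r$-gon. Let
\[T=\{t\in G\mid \eta(t)\in W_q\text{ and }\psi(t)\in W_p\}.\]
Given $x\in G$, there is exactly one $i$ such that $\eta(x-f)\in W_q$ for $f\in B_i$, and then there is exactly one $f\in B_i$ such that $\psi(x-f)\in W_p$. So $T$ is a complement of $F$. It is invariant under $\ker\eta\cap\ker\psi$, which has finite index.
\end{proof}

This argument shows that the condition in theorem~\ref{str} is also sufficient for $F$ to be a tile. It implies spectrality as well. Indeed, $\sum_{f\in F}\eta(f)^i\psi(f)^j$ vanishes block by block if $p\nmid j$, and it vanishes if $j=0$ and $q\nmid i$. So the $pq$ characters $\eta^i\psi^j$ with $0\leqslant i<q$ and $0\leqslant j<p$ are orthogonal on $F$.

The next lemma reduces to the description of vanishing sums of $pq^{\text{th}}$ roots of unity by de Bruijn~\cite{dB53}.

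\begin{lemma}\label{gons}
Let $S$ be a multiset of $n$ points of the unit circle such that $\sum_{z\in S}z^t=0$ for all positive integers $t$ coprime to $n$. Then $S$ is a disjoint union of $p$-gons, or a disjoint union of $q$-gons.
\end{lemma}

\begin{proof}
Let $S_w$ be the part of $S$ on which $z^n=w$. For $t$ as in the statement and every $k\geqslant0$,
\[0=\sum_{z\in S}z^{t+kn}=\sum_w w^k\sum_{z\in S_w}z^t.\]
Vandermonde matrices are invertible, so each inner sum is zero. Rotate a non-empty $S_w$ into $\mu_n=\mu_p\times\mu_q$, and let $m(u,v)$ be the multiplicity of $uv$ in it. The characters $(u,v)\mapsto u^tv^t$ with $t$ coprime to $n$ are exactly those that are non-trivial on both factors, and $m$ is orthogonal to all of them. So $m$ is the sum of a function of $u$ and a function of $v$. If $u_0$ minimizes $m(u,1)$, then
\[m(u,v)=\bigl(m(u,1)-m(u_0,1)\bigr)+m(u_0,v),\]
and both summands are non-negative integers. Thus $S_w$ is a disjoint union of $q$-gons and $p$-gons, and the same is true of $S$. Finally, the only solutions of $ip+jq=pq$ in non-negative integers are $(i,j)=(q,0)$ and $(i,j)=(0,p)$.
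\end{proof}

\begin{proof}[Proof of theorem~\ref{str}]
The complements of $F$ form a non-empty, closed, translation invariant subset $X$ of $\{0,1\}^G$. As $G$ is abelian, $X$ carries an invariant Borel probability measure. Let $\ZZ[G]$ act on $L^2(X)$ by $([g]\varphi)(T)=\varphi(T+g)$. From now on, let $\varphi$ be the indicator function of the event $0\in T$. Then $\sum_{f\in F}[f]\varphi=1$, so $\varphi$ has mean $1/n$ and variance $(n-1)/n^2$. For $a\in\ZZ[G]$, the function $a\varphi$ is integer-valued and has mean $a(1)/n$. Bochner's theorem, applied to the correlations of $\varphi-1/n$, gives a finite measure $\sigma$ on $\widehat G$ such that
\begin{equation}\label{var}
\Var(a\varphi)=\int|a(\chi)|^2\,d\sigma(\chi)\qquad\text{for all }a\in\ZZ[G].
\end{equation}

Let $\Phi_t=\sum_{f\in F}[tf]$. The dilation lemma states that $\Phi_t\varphi=1$ almost everywhere for all positive $t$ coprime to $n$, and we recall its proof. It holds for $t=1$. If it holds for $t$, and $r\nmid n$ is a prime, then almost everywhere
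\[\Phi_{rt}\varphi\equiv\Phi_t^{\,r}\varphi=n^{r-1}\equiv1\pmod r.\]
The non-negative integer-valued function $\Phi_{rt}\varphi$ is therefore at least $1$, and it has mean $1$, so it equals $1$ almost everywhere.

By~\eqref{var}, $\sigma$-almost every $\chi$ satisfies $\Phi_t(\chi)=0$ for all these $t$. For $r\in\{p,q\}$, let $Z_r$ be the set of characters $\chi$ for which the multiset $\chi(F)$ is a disjoint union of $r$-gons. Lemma~\ref{gons} shows that $\sigma$ is concentrated on $Z_p\cup Z_q$.

For an $r$-gonal partition $\PP$ of $F$, let $J_\PP\subseteq\ZZ[G]$ be the ideal generated by the coefficients of $Y,\dots,Y^{r-1}$ in the polynomials
\[\prod_{f\in B}(Y-[f]),\qquad B\in\PP.\]
Let $I_r$ be the product of the ideals $J_\PP$ over the finitely many $r$-gonal partitions, an empty product being $\ZZ[G]$. A character that maps every block of $\PP$ onto an $r$-gon annihilates $J_\PP$. Hence all elements of $I_r$ vanish on $Z_r$.

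We claim that $F$ has partitions of both kinds. Suppose that it has no $q$-gonal partition, so that $Z_q$ is empty. Choose one block $B$ from each $p$-gonal partition, and let $a\in I_p$ be the product of the corresponding sums $\sum_{f\in B}[f]$. By~\eqref{var}, the integer-valued function $a\varphi$ is almost everywhere equal to $a(1)/n$. This is impossible, since $a(1)$ is a power of $p$. The claim follows by symmetry.

At the trivial character, the generators of $J_\PP$ take the values $\pm\binom rj$ with $0<j<r$. Together with the claim, this shows that $r\mid a(1)$ for all $a\in I_r$.

Next we show that $I_p+I_q$ is a proper ideal. Suppose that $1=a+b$ with $a\in I_p$ and $b\in I_q$. At each point of $Z_p\cup Z_q$, one of $a(\chi)$ and $b(\chi)$ is $0$ and the other is $1$. So~\eqref{var} gives
\begin{equation}\label{sum}
\Var(a\varphi)+\Var(b\varphi)=\Var(\varphi)=(n-1)/n^2.
\end{equation}
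We have $p\mid a(1)$, $q\mid b(1)$, and $a(1)+b(1)=1$, so neither of the means $a(1)/n$ and $b(1)/n$ is an integer. If an integer-valued random variable $V$ has mean $k+\theta$, with $k\in\ZZ$ and $0<\theta<1$, then taking expectations in $(V-k)(V-k-1)\geqslant0$ gives $\Var(V)\geqslant\theta(1-\theta)$. Each of the two variances on the left of~\eqref{sum} is therefore at least $(n-1)/n^2$, a contradiction.

Let $\mathfrak m$ be a maximal ideal containing $I_p+I_q$. The field $K=\ZZ[G]/\mathfrak m$ is finitely generated as a ring, and is therefore finite. After possibly interchanging $p$ and $q$, we may assume that its characteristic is not $q$. Since $\mathfrak m$ is prime, it contains $J_\PP$ for some $p$-gonal partition $\PP$, and $J_\QQ$ for some $q$-gonal partition $\QQ$. Let $\rho\colon G\to K^\times$ be the homomorphism given by reduction modulo $\mathfrak m$.

For each $B\in\PP$, the polynomial $\prod_{f\in B}(Y-\rho(f))$ has the form $Y^p-c$, so $\rho^p$ is constant on $B$. For $C\in\QQ$, the polynomial $\prod_{f\in C}(Y-\rho(f))$ has the form $Y^q-c$ with $c\ne0$, and it is separable. So $\rho(C)$ is a coset of a subgroup of order $q$ of $K^\times$, and so is $\rho^p(C)$, because $p\neq q$. As $\PP$ has only $q$ blocks, the values of $\rho^p$ on these blocks are precisely the $q$ elements of $\rho^p(C)$. We take $\eta$ to be the composition of $\rho^p$ with an embedding of the cyclic group $K^\times$ into the unit circle.
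\end{proof}

\section{Proof of aperiodicity}

Let $\ZZ_2$ denote the $2$-adic integers, and $\nu$ the $2$-adic valuation. A function on a free abelian group of finite rank is called periodic if it is invariant under a subgroup of finite index.

\begin{definition}
Let $\Gamma$ be a free abelian group of finite rank. A \emph{constraint modulo $N$} is a list of $N$ pairs $(u_i,y_i)\in\Gamma\times\ZZ/N\ZZ$. A function $f\colon\Gamma\to\ZZ/N\ZZ$ satisfies it if, for every $\gamma\in\Gamma$, the $N$ values $f(\gamma+u_i)+y_i$ are distinct.
\end{definition}

\begin{theorem}\label{sys}
For some $\Gamma$ and some product $N$ of eight distinct primes, there is a finite system of constraints modulo $N$ that has a solution, but no periodic solution.
\end{theorem}

\begin{proof}[Proof that theorem~\ref{sys} implies theorem~\ref{neg}]
Let $G=\Gamma\times\ZZ$. The complements of $F_1=\{0\}\times\{0,\dots,N-1\}$ are exactly the sets
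\[T_f=\{(\gamma,y)\in G\mid y\equiv f(\gamma)\bmod N\},\qquad f\colon\Gamma\to\ZZ/N\ZZ.\]
To each constraint of the system we attach the set of the points $(-u_i,y_i)\in G$, where $y_i$ is represented in $\{0,\dots,N-1\}$. These $N$ points are distinct, since the constraint has a solution, and $T_f$ is a complement of this set if and only if $f$ satisfies the constraint. If $T_f$ is periodic then so is $f$. We thus have sets $F_1,\dots,F_r\subseteq G$ of cardinality $N$ that have a common complement, but no periodic common complement.

If $L$ is large, there is a partition $\{0,\dots,L-1\}=E_1\cup\dots\cup E_r$ such that each $E_i$ meets $M=[L/3,2L/3]\cap\ZZ$, and
\begin{equation}\label{meet}
E_i\cap(E_j+h)\ne\varnothing\qquad\text{for all }i,j\text{ and all }0<|h|\leqslant 2L/3.
\end{equation}
Indeed, assign the points to the parts independently and uniformly at random. For each such $h$ there are at least $L/9$ disjoint pairs of points at distance $|h|$, so a given instance of~\eqref{meet} fails with probability at most $(1-r^{-2})^{L/9}$. The probability that $E_i$ misses $M$ is also exponentially small, and there are only $O(r^2L)$ conditions.

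The set
\[F=\bigcup_{i=1}^rF_i\times E_i\subseteq G\times\ZZ\]
has cardinality $NL$. If $A$ is a common complement of the $F_i$, then $A\times L\ZZ$ is a complement of $F$, so $F$ is a tile.

Conversely, let $T$ be a complement of $F$, and fix $x\in G$. Consider the triples $(a,z,i)$ with $(a,z)\in T$ and $x\in a+F_i$. The corresponding sets $z+E_i$ partition $\ZZ$. By~\eqref{meet}, two distinct values of $z$ that occur differ by more than $2L/3$. So if $z$ occurs, the points of $z+M$ can be covered only by triples with this same $z$. It follows that every index $i$ occurs with $z$, and by disjointness it does so exactly once. The intervals $z+\{0,\dots,L-1\}$ therefore partition $\ZZ$, and exactly one of the values $z$ lies in $\{0,\dots,L-1\}$.

We have shown that, for all $x$ and $i$, there is exactly one $(a,z)\in T$ with $0\leqslant z<L$ and $x\in a+F_i$. Hence
\[A=\{a\in G\mid(a,z)\in T\text{ for some }0\leqslant z<L\}\]
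is a common complement of the $F_i$. If $T$ were periodic, then $A$ would be periodic too.
\end{proof}

Let $\LL$ be the following set of six linear forms in $v=(x,y)$, grouped into three pairs:
\[\{x,\ x+2y\},\qquad\{y,\ 2x+y\},\qquad\{x+y,\ x-y\}.\]
We will use these immediate properties.
\begin{itemize}
\item The forms in a pair $\{\ell,\ell'\}$ are congruent modulo $2$, and $(\ell,\ell')$ maps $\ZZ^2$ onto $\{(m,m')\in\ZZ^2\mid m\equiv m'\bmod2\}$.
\item At a vector in $\ZZ_2^2\setminus2\ZZ_2^2$, exactly one pair takes even values, and this pair determines the vector modulo $2$. Exactly one of the two even values has valuation $1$.
\end{itemize}
For non-zero $m\in\ZZ_2$, let
\[\tau(m)=\bigl(\nu(m)\bmod2,\ \ 2^{-\nu(m)}m\bmod4\bigr)\in\ZZ/2\ZZ\times(\ZZ/4\ZZ)^\times.\]
Let $\Omega$ be the finite set of the tuples $(\tau(\ell(w)))_{\ell\in\LL}$, where $w$ runs over the vectors in $\ZZ_2^2$ at which none of the six forms vanishes.

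\begin{lemma}\label{digits}
There are functions $\alpha_\ell\colon\ZZ\to\ZZ/2\ZZ$ and $\beta_\ell\colon\ZZ\to(\ZZ/4\ZZ)^\times$, for $\ell\in\LL$, such that
\begin{enumerate}
\item[(i)] the tuple $\bigl(\alpha_\ell(\ell(v)),\beta_\ell(\ell(v))\bigr)_{\ell\in\LL}$ lies in $\Omega$ for every $v\in\ZZ^2$, and
\item[(ii)] for some $z_0\in\ZZ^2$, we have $\alpha_\ell(m)=0$ whenever $m-\ell(z_0)$ is odd.
\end{enumerate}
For any functions that satisfy \textup{(i)} and \textup{(ii)}, no $\alpha_\ell$ is periodic.
\end{lemma}

\begin{proof}
For existence, choose $z\in\ZZ_2^2$ outside the null set on which some form takes a value in $\ZZ$. Set $(\alpha_\ell(m),\beta_\ell(m))=\tau(m-\ell(z))$, and take $z_0\equiv z\bmod2$.

Now assume (i) and (ii). We construct by induction vectors $z_k\in\ZZ^2$, with $z_{k+1}\equiv z_k\bmod2^{k+1}$, such that for all $\ell$
\begin{equation}\label{ind}
\alpha_\ell(m)\equiv k\bmod 2\qquad\text{whenever }\nu(m-\ell(z_k))=k.
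\end{equation}
The case $k=0$ is (ii). Suppose that $z_k$ has been found.

Let $v\in\ZZ^2\setminus2\ZZ^2$. By (i) at the point $z_k+2^kv$, there are $j\geqslant0$ and $w\in\ZZ_2^2\setminus2\ZZ_2^2$, depending on $v$, such that for all $\ell$
\begin{equation}\label{wit}
(\alpha_\ell,\beta_\ell)\bigl(\ell(z_k)+2^k\ell(v)\bigr)=\tau(2^j\ell(w)).
\end{equation}
The first component of~\eqref{wit} is $k$ for the two pairs that are odd at $v$, and $j$ for the two pairs that are odd at $w$. Some pair is odd at both vectors, so $j\equiv k\bmod2$. The pair that is even at $w$ contains a form whose first component is $j+1$, so this pair is also even at $v$. Therefore
\[w\equiv v+2e(v)\bmod4\qquad\text{for some }e(v)\in(\ZZ/2\ZZ)^2.\]

For odd $m$, define $\delta_\ell(m)\in\ZZ/2\ZZ$ by
\[\beta_\ell(\ell(z_k)+2^km)\equiv m+2\delta_\ell(m)\bmod4.\]
The second component of~\eqref{wit} gives $\delta_\ell(\ell(v))=\ell(e(v))$ whenever $\ell(v)$ is odd. For a pair $\{\ell,\ell'\}$, it follows that $\delta_\ell(m)=\delta_{\ell'}(m')$ for all odd $m$ and $m'$. So $\delta_\ell$ is a constant that depends only on the pair containing $\ell$.

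Let $s\in\{0,1\}$ be the sum of the three constants modulo $2$. The three numbers $\delta_\ell+s$ sum to zero modulo $2$, so there is $e_0\in\ZZ^2$ with $\ell(e_0)\equiv\delta_\ell+s$ for all $\ell$. The vectors $e(v)$ and $e_0+sv$ agree modulo $2$ under the forms that are odd at $v$, and two of these forms are independent modulo $2$. Hence $e(v)\equiv e_0+sv$, which means that
\begin{equation}\label{four}
w\equiv(1+2s)(v-2e_0)\bmod4.
\end{equation}

Let $z_{k+1}=z_k+2^{k+1}e_0$, and suppose that $\nu(m-\ell(z_{k+1}))=k+1$. Then $m=\ell(z_k)+2^km'$ with $m'-2\ell(e_0)\equiv2\bmod4$. Choose $v\in\ZZ^2$ with $\ell(v)=m'$ and $\ell'(v)=m'+2$, where $\ell'$ is paired with $\ell$. These two values differ modulo $4$, so $v\notin2\ZZ^2$. By~\eqref{four} we have $\nu(\ell(w))=1$, and then~\eqref{wit} gives $\alpha_\ell(m)\equiv j+1\equiv k+1$. This completes the induction.

Finally, let $P$ be a positive integer and $k=\nu(P)$. By~\eqref{ind},
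\[\alpha_\ell(\ell(z_{k+1})+P)\equiv k,\qquad\alpha_\ell(\ell(z_{k+1})+2P)\equiv k+1,\]
so $P$ is not a period of $\alpha_\ell$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{sys}]
For $\ell\in\LL$, let $e_\ell\in\ZZ^2$ be a generator of the kernel of $\ell$, and let
\[A_\ell=\ZZ/2\ZZ\times(\ZZ/4\ZZ)^\times\times\ZZ/2\ZZ.\]
Let $A_0\subseteq\prod_\ell A_\ell$ consist of the tuples $(\alpha_\ell,\beta_\ell,s_\ell)_{\ell\in\LL}$ such that $(\alpha_\ell,\beta_\ell)_{\ell\in\LL}$ lies in $\Omega$ and
\begin{equation}\label{clock}
s_x+s_y+s_{x+y}=1,\qquad\alpha_\ell=0\ \text{ whenever }\ell(s_x,s_y)=1.
\end{equation}
Let $J=\LL\cup\{0\}$, and choose distinct odd primes $q_j>|A_j|$ for $j\in J$. We use one further index $*$, with $q_*=2$. Let $N$ be the product of these eight primes, and let
\[\Gamma=\ZZ^2\oplus\bigoplus_{j\in J}\bigoplus_{a\in A_j}\ZZ h_{j,a}.\]

A function $f\colon\Gamma\to\ZZ/N\ZZ$ is the same as a family of functions $f_j\colon\Gamma\to\ZZ/q_j\ZZ$, for $j\in J\cup\{*\}$. If $Q\mid N$, a constraint modulo $Q$ on the reduction of $f$ is equivalent to a constraint modulo $N$ on $f$: replace each pair $(u,y)$ by all pairs $(u,y')$ with $y'\equiv y\bmod Q$. So we may impose constraints on one or two of the $f_j$ at a time. We write $\Delta_uf_j(\gamma)=f_j(\gamma+u)-f_j(\gamma)$, and we impose constraints of three kinds.

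\smallskip
\emph{Prescribed differences.} The identity $\Delta_uf_j=c$ is a constraint modulo $q_j$, given by the pair $(u,-c)$ together with the pairs $(0,y)$ for $y\ne0$. We impose
\begin{align*}
\Delta_uf_j&=0&&\text{for }u=h_{i,a}\text{ with }i\ne j,\quad j\in J\cup\{*\},\\
\Delta_uf_j&=0&&\text{for }u=q_jh_{j,a},\quad j\in J,\\
\Delta_uf_j&=1&&\text{for }u=\textstyle\sum_{a\in A_j}h_{j,a},\quad j\in J,\\
\Delta_uf_\ell&=0&&\text{for }u=e_\ell,\quad\ell\in\LL,\\
\Delta_uf_*&=0&&\text{for }u\in\{(2,0),(0,2)\}.
\end{align*}

\smallskip
\emph{Slopes.} For $j\in J$, $a\in A_j$, and $c\in\ZZ/q_j\ZZ\setminus\{0,1\}$, we impose on $f_j$ the constraint given by the pairs $(ih_{j,a},-ic)$ with $0\leqslant i<q_j$.

Let us solve the constraints imposed so far. Fix $j\in J$ and $h=h_{j,a}$. The pairs with $i=0,1$ show that $\Delta_hf_j$ takes values in $\{0,1\}$. Its sum over $q_j$ consecutive points in the direction $h$ is zero modulo $q_j$, so it is constant in this direction. Thus, for another $h'=h_{j,a'}$, the function $f_j(\gamma+th+t'h')$ is affine in each of $t$ and $t'$, and has the form $c_0+c_1t+c_2t'+c_3tt'$. Since $c_1+c_3t'\in\{0,1\}$ for all $t'$, and $q_j\geqslant3$, we have $c_3=0$.

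So the slopes $\Delta_{h_{j,a}}f_j$ depend only on the component $v\in\ZZ^2$ of $\gamma$. They sum to $1$ modulo $q_j$, and there are fewer than $q_j$ of them, so exactly one is equal to $1$. Calling its index $g_j(v)\in A_j$, we obtain
\begin{equation}\label{form}
f_j\Bigl(v+\sum_{i,a}t_{i,a}h_{i,a}\Bigr)=f_j(v)+t_{j,g_j(v)}\qquad\text{for }j\in J.
\end{equation}
Moreover, $f_\ell(v)$ and $g_\ell(v)$ depend only on $\ell(v)$, and $f_*$ depends only on $v$ modulo $2$. Conversely, all functions of this form satisfy the constraints of the first two kinds.

\smallskip
\emph{Exclusions.} Suppose that $j\ne j'$ and $u,u'\in\Gamma$ satisfy
\[\Delta_{u'}f_j=\Delta_u\Delta_uf_j=0,\qquad\Delta_uf_{j'}=\Delta_{u'}\Delta_{u'}f_{j'}=0,\]
and that, for some constant $c$, the functions $\lambda=\Delta_uf_j$ and $\lambda'=\Delta_{u'}f_{j'}+c$ take values in $\{0,1\}$. Let $D=\{(0,0),(1,0),(0,1)\}\subseteq\ZZ/q_j\ZZ\times\ZZ/q_{j'}\ZZ$. Consider the constraint on $(f_j,f_{j'})$ given by the pairs $(0,y)$ with $y\notin D$ and the three pairs
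\[\bigl(u+u',(0,c)\bigr),\qquad\bigl(-u,(1,0)\bigr),\qquad\bigl(-u',(0,1-c)\bigr).\]
After subtracting $(f_j(\gamma),f_{j'}(\gamma))$, the values that come from these three pairs at $\gamma$ are
\[(\lambda,\lambda'),\qquad(1-\lambda,0),\qquad(0,1-\lambda').\]
They are the three elements of $D$ unless $\lambda=\lambda'=1$, in which case the last two coincide. So this constraint says exactly that $\lambda$ and $\lambda'$ are nowhere both equal to $1$.

For every $\ell\in\LL$ and $a\in A_\ell$, we impose it with $j=\ell$ and $u=h_{\ell,a}$, and with each of the following choices:
\begin{itemize}
\item $j'=0$, $u'=h_{0,\omega}$, and $c=0$, for every $\omega\in A_0$ with $\omega_\ell\ne a$;
\item $j'=*$, $u'=e_\ell$, and $c$ equal to the third component of $a$.
\end{itemize}
In each case the hypotheses above follow from the constraints of the first two kinds. The exclusions are then equivalent to the statements that, for all $v\in\ZZ^2$,
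\begin{equation}\label{link}
g_0(v)=(g_\ell(v))_{\ell\in\LL},\qquad s_\ell(v)=\Delta_{e_\ell}f_*(v),
\end{equation}
where $s_\ell(v)$ denotes the third component of $g_\ell(v)$. This completes the description of the system.

\smallskip
Being a function of $v=(x,y)$ modulo $2$, the function $f_*$ has the form $\kappa xy+c_0+c_1x+c_2y$. In $\ZZ/2\ZZ$ we have
\begin{equation}\label{diffs}
\begin{gathered}
\Delta_{e_x}f_*=\kappa x+c_2,\qquad\Delta_{e_y}f_*=\kappa y+c_1,\\
\Delta_{e_{x+y}}f_*=\kappa(x+y+1)+c_1+c_2,
\end{gathered}
\end{equation}
and the sum of these three differences is $\kappa$.

To construct a solution, take $\alpha_\ell$, $\beta_\ell$, and $z_0=(x_0,y_0)$ from lemma~\ref{digits}. Put $f_*=(x-x_0)(y-y_0)\bmod2$ and
\[g_\ell(v)=\bigl(\alpha_\ell(\ell(v)),\ \beta_\ell(\ell(v)),\ \Delta_{e_\ell}f_*(v)\bigr).\]
This function is invariant under $e_\ell$, so it depends only on $\ell(v)$. By (i), (ii), and~\eqref{diffs}, the tuple $g_0(v)=(g_\ell(v))_{\ell\in\LL}$ lies in $A_0$. The functions defined by~\eqref{form} with $f_j(v)=0$ then satisfy~\eqref{link}, and together with $f_*$ they solve the system.

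Conversely, let $f$ be any solution, and write the first two components of $g_\ell(v)$ as $\alpha_\ell(\ell(v))$ and $\beta_\ell(\ell(v))$. Since $g_0(v)\in A_0$, condition (i) of lemma~\ref{digits} follows from~\eqref{link}. The first equation in~\eqref{clock}, together with~\eqref{link} and~\eqref{diffs}, forces $\kappa=1$. Therefore $(s_x(v),s_y(v))\equiv v-z_0\bmod2$ for a fixed $z_0\in\ZZ^2$, and the second part of~\eqref{clock} gives condition (ii). If $f$ were periodic, then its slopes would be periodic, and hence so would the functions $\alpha_\ell$. This contradicts lemma~\ref{digits}.
\end{proof}

\end{document}
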